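\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz-cd}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{thm*}{Theorem}

\newcommand{\LG}{\mathcal{L}G}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Shv}{\operatorname{Shv}}
\newcommand{\Rep}{\operatorname{Rep}}
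\newcommand{\Coef}{\operatorname{Coef}}
\newcommand{\Isoc}{\operatorname{Isoc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\cat}{\mathsf{DGCat}}
\newcommand{\lmod}{\text{-}\mathsf{mod}}
\DeclareMathOperator*{\colim}{colim}

\title[$\D(G(K))$ in bounded depth and close local fields]{A finite type presentation of $\D(G(K))$ in bounded depth,\\ and the local Langlands categories of close fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group over a complete discretely valued field with algebraically closed residue field. We prove that categorical representations of the loop group of depth at most $r$ are equivalent to coefficient systems for finitely many Moy--Prasad quotients, each of finite dimension. This holds for all real $r\ge 0$, for $\D$-modules, and for \'etale sheaves in equal or mixed characteristic. We deduce a categorical form of the Deligne--Kazhdan principle. Suppose that two non-archimedean local fields have the same ring of integers modulo the $n$-th power of the maximal ideal. Then, for every unramified group, their Hecke categories of depth $<n$ are monoidally equivalent, and the depth $<n$ parts of their local Langlands categories $\Shv(\Isoc_G)$ are equivalent. The residue characteristic is arbitrary.
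\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main theorem of this paper describes the categorical representations of a loop group of bounded depth in terms of finitely many algebraic groups of finite dimension. Its principal consequence is that the local Langlands category of a local field, cut off at depth $<n$, depends only on the ring of integers modulo $\pi^n$. We recall the classical models for these two statements in~\ref{intro1}. The main theorem and its proof are discussed in~\ref{intro2}, and the applications in~\ref{intro3} and~\ref{intro4}.

\subsection{Some classical theorems in bounded depth}\label{intro1}

Let $G$ be a reductive group over a non-archimedean local field $F$, and let $G_{y,r+}$ be its Moy--Prasad subgroups~\cite{MP}. A smooth complex representation $V$ of depth $\le r$ is the homology of a coefficient system on the building:
\begin{equation}\tag{1}\label{e1}
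V\simeq\colim_{y}V^{G_{y,r+}}.
\end{equation}
This is the resolution of Schneider and Stuhler~\cite{SS}; see also~\cite{MS,BKV}. There is a converse, which characterizes the coefficient systems that arise in this way, see~\cite{Wang,Dat}.

Next, call two local fields $F,F'$ \emph{$n$-close} if $\fo_F/\pi^n\simeq\fo_{F'}/\pi'^n$. For example, a $p$-adic field with ramification index $e$ and residue field $\mathbb F_q$ is $e$-close to $\mathbb F_q(\!(t)\!)$. Deligne~\cite{Del} showed that $n$-close fields have the same Weil group modulo the $n$-th upper ramification subgroup:
\begin{equation}\tag{2}\label{e2}
W_F/I_F^n\simeq W_{F'}/I_{F'}^n.
\end{equation}
The automorphic counterpart is an isomorphism between the Hecke algebras of the $n$-th congruence subgroups of a split group:
\begin{equation}\tag{$2'$}\label{e3}
H(G(F),K_n)\simeq H(G(F'),K_n').
\end{equation}
Kazhdan~\cite{Kaz} proved this for sufficiently close fields. That $n$-closeness is enough follows from a presentation of a Hecke algebra by generators and relations, due to Howe for $GL_m$ and to Ganapathy in general~\cite{Howe,Gan}.

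\subsection{The main theorem}\label{intro2}

Now let $G$ be split, and let $\LG$ be its loop group over an algebraically closed field. For $G$ semisimple and simply connected, Tao and Travkin~\cite{TT1} proved that $\D(\LG)$ is the monoidal colimit of the categories $\D(P)$ attached to the standard parahoric subgroups. Those subgroups have infinite dimension, and they remember the whole valuation ring. We will show that in bounded depth they can be replaced by quotients of finite dimension.

Fix a real number $r\ge0$. Cut the closed fundamental alcove along the hyperplanes on which an affine root takes the value $0$ or $r$. This produces a finite poset $\Sigma$ of cells. Each $\tau\in\Sigma$ has a parahoric subgroup $P_\tau$ and a Moy--Prasad subgroup $U_\tau=G_{\tau,r+}$. Informally, a \emph{coefficient system of level $r$} consists of:
\begin{itemize}
\item a category $C_\tau$ with an action of $P_\tau/U_\tau$, for each $\tau\in\Sigma$;
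\item coherent $P_\rho$-equivariant equivalences $C_\rho\simeq C_\tau^{U_\rho}$, whenever $\tau$ is a face of $\rho$;
\item an equivariant structure for $\pi_0(\LG)$.
\end{itemize}
The precise definition is in~\ref{orbit}.

\begin{thm*}[\ref{main}]
The functor $C\mapsto(C^{U_\tau})_{\tau\in\Sigma}$ is an equivalence from categorical representations of $\LG$ of depth $\le r$ to coefficient systems of level $r$.
\end{thm*}

The theorem holds for $\D$-modules and for \'etale sheaves. In the second case $\LG$ may be a Witt vector loop group.

\subsubsection{Remarks}
\begin{enumerate}[label=(\arabic*)]
\item The depth filtration on categorical representations was introduced by Yang~\cite{Yang}, using~\cite{BGO}. Further work on it by Dhillon, Varshavsky and Yang is announced in~\cite{Ga}.
\item In depth zero, the theorem is a close relative of the colimit presentation of the affine Hecke category~\cite{TT2}. That result has been revisited and extended by Li, Nadler, Varshavsky and Yun~\cite{LNVY}. Both papers are organized around a Coxeter group. When $r$ is not an integer, our cells are not indexed by subsets of a Dynkin diagram. These values of $r$ are what allows us to reach the full range of~\eqref{e2}.
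\item Tao and Travkin point out in~\cite[1.2.3]{TT1} that their descent argument does not pass to subcategories of invariants, since full faithfulness can be lost in a colimit. We compute the colimit of the subcategories directly, and obtain full faithfulness only at the end (Proposition~\ref{projector}).
\end{enumerate}

\subsubsection{Outline of the proof}
Following~\eqref{e1}, we attach to a coefficient system $C$ the representation
\[
L(C)=\colim_{\tau}\operatorname{Ind}_{P_\tau}^{\LG^\circ}C_\tau .
\]
The task is to show that $L(C)^{U_x}\simeq C_x$ for every point $x$ of the closed alcove.

Filter the building by Schubert cells, and collect those cells which the geodesic flow toward $x$ carries into a common cell $\bg$. After taking $U_x$-invariants, all cells in one collection contribute the same category. The remaining faces of $\bg$ form a contractible complex. Since parahoric flag varieties are proper, attaching a collection is a pushout along a map of diagrams which induces an equivalence on colimits. So only the cell of $x$ contributes.

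Contraction along geodesics is the classical method for~\eqref{e1}. The computation of a colimit of categories one Schubert cell at a time is due to Varshavsky for trivial coefficients (see~\cite[1.5]{TT1}), and it is also the method of~\cite{TT2}.

\subsection{Hecke categories of close fields}\label{intro3}

When $r<n$, the notion of coefficient system involves the valuation ring only modulo $\pi^n$. This gives a categorification of~\eqref{e3}.

\begin{thm*}[\ref{close}]
Let $\LG$ and $\LG'$ be the loop groups of $G$ over two $n$-close fields, and let $r<n$. Their $\infty$-categories of categorical representations of depth $\le r$ are equivalent. For every point $y$ of the closed alcove there is a monoidal equivalence
\[
\Shv(G_{y,r+}\backslash\LG/G_{y,r+})\simeq\Shv(G'_{y,r+}\backslash\LG'/G'_{y,r+}).
\]
\end{thm*}

No isomorphism between the Schubert varieties of the two loop groups is involved. In depth zero, such comparisons are due to Bando~\cite{Bando} and to Yun and Zhu~\cite{YZ}; see~\cite{BC} for a motivic version. The plan of comparing characteristics by means of a presentation comes from~\cite{Howe,Gan,YZ}.

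\subsection{The local Langlands category}\label{intro4}

Let $G$ be an unramified group over $F$. The automorphic side of the categorical local Langlands conjecture is the category $\Shv(\Isoc_{G,F})$ of sheaves on the stack of $G$-isocrystals~\cite{Zhu}. Its relation to the category of Fargues and Scholze~\cite{FS} is the subject of~\cite{GHILZ}. It is glued from the derived categories $\Rep(G_b(F))$ of smooth representations, where $b$ runs over the Kottwitz set $B(G)$. Let $\Shv(\Isoc_{G,F})_{\le r}$ be the subcategory generated by the extensions by zero $i_{b!}V$ of representations $V$ of depth $\le r$. As $r$ grows, these subcategories generate the whole category.

\begin{thm*}[\ref{llc}]
If $F$ and $F'$ are $n$-close and $r<n$, there is an equivalence
\[
\Shv(\Isoc_{G,F})_{\le r}\simeq\Shv(\Isoc_{G,F'})_{\le r}.
\]
For all $b\in B(G)$ and $s\le r$, it carries $i_{b!}\Rep(G_b(F))_{\le s}$ onto $i_{b!}\Rep(G_b(F'))_{\le s}$.
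\end{thm*}

Thus one value of $n$ works for all the groups $G_b$ at once, and for all the gluing between them. For instance, the categories for $\mathbb Q_p$ and $\mathbb F_p(\!(t)\!)$ agree in depth $<1$. Also, each bounded depth part of the category for $\mathbb F_p(\!(t)\!)$ embeds fully faithfully into the category for $\mathbb Q_p(p^{1/n})$ once $n$ exceeds the depth.

In view of~\eqref{e2}, this is what the categorical conjecture predicts when it preserves depth. It shows that the existence of such a Langlands equivalence can be transferred between close fields (Corollary~\ref{transfer}). The closest earlier result in positive depth that we know is that of Li-Huerta~\cite{LH}, who compares the Fargues--Scholze parameters of representations over sufficiently close fields. We do not prove that our equivalence commutes with Hecke operators.

For the proof, we express $\Shv(\Isoc_{G,F})_{\le r}$ through the trace of Frobenius on the Hecke category of depth $r$ (Theorem~\ref{trace}). The tame analogue of that statement is in~\cite{Zhu}.

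\subsection{Notations and conventions}\label{intro5}

Let $K$ be a complete discretely valued field with valuation ring $\fo$, uniformizer $\pi$, and algebraically closed residue field $k$. We work in one of two settings.
\begin{itemize}
\item \emph{De Rham}: $k$ has characteristic zero, $K=k(\!(\pi)\!)$, and $\Shv$ means $\D$-modules. Ind-schemes are given their reduced structure.
\item \emph{\'Etale}: $k$ has characteristic $p$. All schemes are perfect, and `finite type' and `smooth' are meant up to perfection. We put $\Shv(X)=\operatorname{Ind}D^b_c(X,\Lambda)$, where $\Lambda$ is $\overline{\mathbb F}_\ell$ or $\overline{\mathbb Q}_\ell$ and $\ell\ne p$.
\end{itemize}
Schemes of finite type are separated. We write $\cat$ for presentable DG categories and continuous functors, and we handle questions of size with universes.

Let $G$ be a pinned split connected reductive group over $\BZ$, with maximal torus $T$ and normalizer $N$. Its loop group $\LG$ satisfies $\LG(k)=G(K)$, and $\LG^\circ$ is the neutral component. We map $\bN:=N(\BZ[u^{\pm1}])$ to $G(K)$ by $u\mapsto\pi$. The group $\bN$ surjects onto the extended affine Weyl group, with kernel $T(\BZ)$. The number $r\ge0$ is fixed throughout.

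\section{Collapsing the building toward a point}

This section is combinatorial. Its purpose is to put the cells of an apartment in an order which respects both the geodesic flow and the closure relations among Schubert cells.

\subsection{Cells and their subgroups}\label{cells}

\subsubsection{Definition}
Let $\cB$ be the reduced building of $G(K)$, let $\cA$ be the apartment of $T$, and let $\ba$ be the fundamental alcove, with Iwahori subgroup $I$. For $y\in\cB$, let $P_y$ be the parahoric subgroup, and put $U_y:=G_{y,r+}$. If $y\in\cA$, then $P_y$ is generated by $T(\fo)$ and the affine root groups with $\psi(y)\ge0$. The normal subgroup $U_y\subset P_y$ is generated by $T_{r+}$ and the affine root groups with $\psi(y)>r$.

Let $\Psi$ be the set of functions $\psi$ and $\psi-r$, where $\psi$ is an affine root. A \emph{cell} of $\cA$ is a nonempty set obtained by prescribing the sign ($+$, $-$ or $0$) of every function in $\Psi$. The translates of these cells decompose $\cB$. The groups $P_y$ and $U_y$ depend only on the cell of $y$. We write $\bff\le\bg$ if $\bff$ is a face of $\bg$, and then
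\[
U_\bff\subset U_\bg\subset P_\bg\subset P_\bff .
\]
Let $\Sigma$ be the poset of cells in $\bar\ba$.

\subsubsection{}\label{BT}
We use the following facts from Bruhat--Tits theory~\cite{BT,KP}. Projectivity in mixed characteristic is proved in~\cite{BS}.
\begin{enumerate}[label=(B\arabic*)]
\item For $y,z\in\cA$, each of the groups $U_y$, $U_y\cap U_z$, $U_y\cap P_z$ and $I\cap P_z$ is connected. Each is the product, in any order, of its intersections with the torus and the root groups. The first three are pro-unipotent.
\item The set $\bar\ba$ is a strict fundamental domain for $\LG^\circ(k)$, and the stabilizer of $y$ in this group is $P_y$. In particular, each cell has a \emph{type} $\tau\in\Sigma$. The group $\Omega=\pi_0(\LG)$ has representatives $\dot\omega\in\bN$ which preserve $\ba$. We take $\dot 1=1$.
\item The quotient $\LG^\circ/P_\tau$ is ind-projective. Its $I$-orbits correspond to the cells $\bff\subset\cA$ of type $\tau$. The dimension $d(\bff)$ of an orbit is the number of affine roots which are positive on $\ba$ and negative on $\bff$.
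\end{enumerate}
We write $O_\bff\subset\LG^\circ$ for the double coset corresponding to $\bff$.

\begin{lem}\label{convex}
If $y'$ lies on the segment $[y,z]\subset\cB$, then $U_{y'}=(U_{y'}\cap U_y)(U_{y'}\cap U_z)$.
\end{lem}
\begin{proof}
We may assume that the segment lies in $\cA$. Each root $\alpha$ satisfies $\alpha(y-y')\ge0$ or $\alpha(z-y')\ge0$. Accordingly, the $\alpha$-part of $U_{y'}$ lies in $U_y$ or in $U_z$. Apply (B1), listing the roots of the first kind first.
\end{proof}

\subsection{Radial cells}

Fix $x\in\bar\ba$. For a cell $\bff\subset\cA$, let $\bff^x$ be the cell containing $y+\epsilon(x-y)$, where $y\in\bff$ and $\epsilon>0$ is small. Then $\bff\le\bff^x$. A function in $\Psi$ which is nonzero on $\bff$ has the same sign on $\bff^x$. One which vanishes on $\bff$ has the same sign on $\bff^x$ as at $x$.

Call $\bg$ \emph{radial} if $\bg^x=\bg$. This means that $x$ lies in the affine span of $\bg$. Every cell $\bff^x$ is radial.

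\begin{prop}\label{collapse}
The radial cells can be enumerated as $\bg_0,\bg_1,\dots$, with $x\in\bg_0$, so that the complexes $Y_i=\bar\bg_0\cup\dots\cup\bar\bg_i$ have the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The cells of $Y_i$ which are not in $Y_{i-1}$ are the cells $\bff$ with $\bff^x=\bg_i$.
\item For $i>0$, the complex $\bar\bg_i\cap Y_{i-1}$ is contractible.
\item The union $X_{i,\tau}$ of the $O_\bff$, for $\bff\subset Y_i$ of type $\tau$, is closed in $\LG^\circ$.
\item If $\bff^x=\bg$, then $I\cap P_\bff=I\cap P_\bg$ and $U_\bg\subset U_\bff\cdot(U_x\cap P_\bg)$.
\end{enumerate}
\end{prop}

\begin{proof}
An affine root which is positive on $\ba$ is nonnegative at $x$. So it is negative on $\bff^x$ if and only if it is negative on $\bff$. This proves $d(\bff^x)=d(\bff)$ and the first half of (iv). The second half follows from Lemma~\ref{convex}.

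Let $S(\bg)\subset\Psi$ be the finite set of functions whose sign on $\bg$ differs from their sign at $x$. Order the radial cells lexicographically by $(d(\bg),|S(\bg)|)$, breaking ties arbitrarily. Each value of $d$ is taken finitely often, and the cell of $x$ comes first.

Let $\bff$ be a face of a radial cell $\bg$. Then $d(\bff^x)=d(\bff)\le d(\bg)$. A function in $S(\bff^x)$ is nonzero on $\bff$, so it has the same sign on $\bff^x$ and on $\bg$. Hence $S(\bff^x)\subset S(\bg)$, with equality only if $\bff^x=\bg$. Thus $\bff^x$ either equals $\bg$ or precedes it, and (i) follows.

By (i), $X_{i,\tau}/P_\tau$ consists of all orbits of dimension $<d(\bg_i)$ and some orbits of dimension $d(\bg_i)$. This proves (iii).

For (ii), put $\bg=\bg_i$ and work in its affine span, which contains $x$. Let $\varphi_j\ge0$ be the inequalities defining the facets of the polytope $\bar\bg$. A face $\bff$ has $\bff^x\ne\bg$ exactly when it lies in a facet with $\varphi_j(x)\le0$. There is such a facet, because $x\notin\bg$. Choose $z\in\bg$ and put $x'=x+\epsilon(x-z)$. For small $\epsilon>0$, we have $\varphi_j(x)\le0$ if and only if $\varphi_j(x')<0$. Therefore $\bar\bg\cap Y_{i-1}$ is the part of $\bar\bg$ visible from the exterior point $x'$. Projection from $x'$ maps it homeomorphically onto a nonempty convex set.
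\end{proof}

\section{A blow-up square for categorical representations}

We now set up categorical representations in a way that covers both settings. We then prove the one descent statement which the main theorem needs.

\subsection{Categorical representations}

\subsubsection{The ambient category}\label{ambient}
\'Etale sheaves do not satisfy the categorical K\"unneth formula. We use the remedy of Gaitsgory, Rozenblyum and Varshavsky, which is described in~\cite[\S2]{Ga}. The operations $f^!$ and $f_*$ make $\Shv$ a functor from correspondences of finite type schemes to $\cat$, and this functor is a commutative algebra for Day convolution. Let $\V$ be the closed symmetric monoidal $(\infty,2)$-category of its modules, called $\mathrm{AGCat}$ in~\cite{Ga}. An object $M$ has values $M(S)\in\cat$, indexed by finite type schemes $S$. In the de Rham setting $\V$ is simply $\cat$. We use the following properties.
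\begin{enumerate}[label=(V\arabic*)]
\item Limits and colimits in $\V$ are computed on values, and equivalences are detected on values.
\item A finite type scheme $X$ defines an object $[X]$ with $[X](S)=\Shv(X\times S)$. This is a symmetric monoidal functor, which sends $f$ to $f_*$. The object $[X]$ is self-dual, and the dual of $f_*$ is $f^!$. In $\V$, the map $f_*$ has right adjoint $f^!$ if $f$ is proper, and left adjoint $f^*$ if $f$ is smooth.
\item If the transition maps of a diagram have right adjoints, then its colimit is the limit along those adjoints. A map out of such a colimit has a right adjoint if all of its components do.
\end{enumerate}

As in~\cite{Ber,Ras}, we extend $[-]$ to infinite type. If $X=\lim X_j$, where the transition maps are smooth with affine spaces as fibers, then $[X]$ is the limit of the $[X_j]$ along $f_*$. It is also their colimit along $f^*$. For an ind-scheme built from such $X$ by finitely presented closed embeddings, we take the colimit. The extended functor is again symmetric monoidal. Moreover, $\Hom_\V([X],\one)$ is the category of sheaves on $X$ defined by means of $!$-pullbacks.

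\subsubsection{Definition}
Let $H$ be $\LG$, one of the subgroups from~\ref{cells}, or a product of such groups. Then $[H]$ is an algebra in $\V$. A \emph{categorical representation} of $H$ is a module for this algebra, and these form the category $H\lmod$. We abbreviate $\otimes_{[H]}$ to $\otimes_H$. An element $g\in H(k)$ gives an object $\delta_g$ of $[H]$.

The next lemma is standard for $\D$-modules~\cite{Ber}.

\begin{lem}\label{formal}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If a map of $H$-modules has an adjoint in $\V$, then it has an adjoint in $H\lmod$.
\item Let $X\to Y$ be an $H$-torsor, where $H$ is connected pro-solvable or parahoric. Then $[X]\otimes_H\one\simeq[Y]$.
\item Let $U$ be connected and pro-unipotent, and let $C$ be a $U$-module. Then $C^U\to C$ is fully faithful and has a right adjoint. The resulting projector is the action of the constant sheaf $e_U$. The map $C^U\to C_U$ is an equivalence, so $(-)^U$ commutes with colimits and with tensoring by objects of $\V$.
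\end{enumerate}
\end{lem}
\begin{proof}
(i) The action map is the composite of the shearing automorphism of $[H]\otimes C$ with the projection to $C$. For each of these two maps, the square defined by a map of modules remains commutative after passing to adjoints.

(ii) This is clear for a trivial torsor. It is Zariski local on $Y$, since both sides are modules for $\Shv(Y)$. This settles the pro-solvable case. By (V3) and descent for $!$-pullback, the assertion can also be checked on the \v Cech nerve of a smooth proper cover. A torsor under a parahoric containing $I$ reduces to $I$ on the cover $X/I\to Y$.

(iii) The projection $[U]\to\one$ has a left adjoint. It is fully faithful because $U$ is acyclic, and $U$-linear by (i). Apply $\underline{\Hom}_U(-,C)$ and $(-)\otimes_UC$ to this retraction.
\end{proof}

If $U$ is normal in $H$, it follows that $H/U$-modules are the same as $H$-modules with $C^U=C$. We write $e_y$ for $e_{U_y}$. By Lemma~\ref{convex} and (B1),
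\begin{equation}\tag{$\diamond$}\label{idem}
e_y\,e_{y'}\,e_z\simeq e_y\,e_z\qquad\text{for }y'\in[y,z].
\end{equation}

\subsection{The pushout}

\begin{lem}\label{push}
Let $f:B'\to B$ be a map in $\cat$, with right adjoint $f^R$. Let $A'\subset B'$ and $A\subset B$ be full embeddings in $\cat$, with right orthogonals $N'$ and $N$. Assume that $f(A')\subset A$, that $f^R(A)\subset A'$, and that $f$ restricts to an equivalence $N'\to N$. Then $B\simeq A\sqcup_{A'}B'$.
\end{lem}
\begin{proof}
Let $i^!$ denote the right adjoint of either embedding. We must show that $(i^!,f^R):B\to A\times_{A'}B'$ is an equivalence. Since $f(A')\subset A$, the functor $f^R$ maps $N$ to $N'$, where it is inverse to $f$. Hence $(i^!,f^R)$ is conservative.

An object of the fiber product is a pair $(a,b')$ with an identification $a':=f^Ra\simeq i^!b'$. The left adjoint sends it to $b=a\sqcup_{fa'}fb'$. If $n'\in N'$ is the cone of $a'\to b'$, there is a triangle $a\to b\to fn'$. Therefore $i^!b\simeq a$. Applying $f^R$ gives a triangle $a'\to f^Rb\to n'$, so $b'\to f^Rb$ is an isomorphism. Thus the unit of the adjunction is invertible, and the lemma follows.
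\end{proof}

\subsubsection{}\label{setup}
Let $I\subset P'\subset P$ be parahoric subgroups, and let $U\subset I$ be connected and pro-unipotent. Let $Z\subset X\subset\LG^\circ$ be closed finite unions of $(I,P)$-double cosets. Let $X'\subset X$ be a closed union of $(I,P')$-double cosets, and put $Z'=Z\cap X'$. Finally, let $C$ be a $P$-module, and let $C'\to C$ be a map of $P'$-modules which has a right adjoint. We obtain a square
\[
\begin{tikzcd}
{[Z']^U\otimes_{P'}C'}\ar[r]\ar[d]&{[X']^U\otimes_{P'}C'}\ar[d,"f"]\\
{[Z]^U\otimes_PC}\ar[r]&{[X]^U\otimes_PC.}
\end{tikzcd}
\]

\begin{prop}\label{blowup}
The map $f$ has a right adjoint. If the map
\[
[X'\smallsetminus Z']^U\otimes_{P'}C'\to[X\smallsetminus Z]^U\otimes_PC
\]
is an equivalence, then the square is a pushout.
\end{prop}
\begin{proof}
Let $i$ and $j$ be the embeddings of $Z$ and $X\smallsetminus Z$ into $X$. The adjunctions $(i_*,i^!)$ and $(j^*,j_*)$ and the triangle $i_*i^!\to\mathrm{id}\to j_*j^*$ are equivariant for $I\times P$. So they persist after applying $(-)^U\otimes_PC$. On values, the lower map is therefore fully faithful, with right orthogonal $[X\smallsetminus Z]^U\otimes_PC$. The same holds for the upper map. By Lemma~\ref{push}, it remains to show that $f^R$ exists and carries the lower left corner into the upper left corner. Factor $f$ as
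\[
[X']^U\otimes_{P'}C'\xrightarrow{f_1}[X']^U\otimes_{P'}C\xrightarrow{f_2}[X]^U\otimes_{P'}C\xrightarrow{f_3}[X]^U\otimes_PC .
\]
The right adjoint of $f_1$ comes from the second factor, so it is natural in the first. The right adjoint of $f_2$ is $!$-restriction, which carries $[Z]$ into $[Z']$ by base change. The map $f_3$ is induced by the bimodule map $[P]\otimes_{P'}[P]\to[P]$. By shearing and Lemma~\ref{formal}(ii), this is the projection $[P/P']\otimes[P]\to[P]$. It has a right adjoint because $P/P'$ is proper, and this adjoint is a bimodule map by Lemma~\ref{formal}(i). So $f_3^R$ is also natural in the first factor.
\end{proof}

\section{Coefficient systems}

We will define coefficient systems as modules over a category enriched in schemes. This keeps all of the coherence data strict, which matters in Section~\ref{s-app}.

\subsection{The orbit category}

\subsubsection{Definition}\label{orbit}
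Let $\cO_r$ be the category with set of objects $\Sigma$ and with morphisms
\[
\cO_r(\rho,\tau)=\{g\in\LG\mid g\rho\ge\tau\}/U_\rho=\coprod_{\omega\in\Omega,\ \omega\rho\ge\tau}P_\tau\dot\omega/U_\rho .
\]
The second equality follows from (B2). It exhibits $\cO_r(\rho,\tau)$ as a disjoint union of schemes of finite type. Composition is multiplication in $\LG$. It is well defined because $g\rho\ge\tau$ implies $g^{-1}U_\tau g\subset U_\rho$.

An \emph{$\cO_r$-module} $C=(C_\tau)$ is a module for the algebra $[\cO_r]=\bigoplus_{\rho,\tau}[\cO_r(\rho,\tau)]$. Each $C_\tau$ is then a $P_\tau/U_\tau$-module. If $\tau\le\rho$, the morphism $1\in\cO_r(\rho,\tau)$ gives a $P_\rho$-linear map $C_\rho\to C_\tau$, and hence a map
\[
C_\rho\to C_\tau^{U_\rho}.
\]
We call $C$ a \emph{coefficient system of level $r$} if all these maps are equivalences. Coefficient systems form a full subcategory $\Coef_r$ of $\cO_r$-modules.

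\subsubsection{Depth}\label{depth}
Put $\cX_\tau=[\LG/U_\tau]$ and $\cX=\bigoplus_\tau\cX_\tau$. Let $\LG\lmod_{\le r}$ be the full subcategory of $\LG\lmod$ generated by the $\cX_\tau$ under colimits and tensoring by $\V$. Proposition~\ref{projector} will show that this agrees with the definition in~\cite{Yang}.

Right multiplication makes $\cX$ a right $[\cO_r]$-module. This gives an adjunction
\[
L:\cO_r\lmod\rightleftarrows\LG\lmod:R,\qquad L(C)=\cX\otimes_{[\cO_r]}C,\qquad R(C)_\tau=C^{U_\tau}.
\]
The functor $R$ lands in $\Coef_r$. It is conservative on $\LG\lmod_{\le r}$, since it is the internal Hom out of the generators.

\begin{lem}\label{formula}
For every $\cO_r$-module $C$, there is a natural $\LG^\circ$-linear equivalence
\[
L(C)\simeq\colim_{\tau\in\Sigma^{\mathrm{op}}}\ [\LG^\circ]\otimes_{P_\tau}C_\tau .
\]
\end{lem}
\begin{proof}
The bar constructions for $\LG^\circ$, $P_\tau$ and $\cO_r(-,\tau)$ form a strict diagram indexed by $\Sigma^{\mathrm{op}}$. Multiplication therefore gives a map of right $[\cO_r]$-modules, whose $\rho$-component is
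\[
\colim_\tau\ [\LG^\circ]\otimes_{P_\tau}[\cO_r(\rho,\tau)]\to[\LG/U_\rho].
\]
The term indexed by $\tau$ is the direct sum of the $[\LG^\circ\dot\omega/U_\rho]$ over those $\omega$ with $\tau\le\omega\rho$. For fixed $\omega$, we thus get a constant diagram on the contractible poset of faces of $\omega\rho$. So the map is an equivalence. Now tensor with $C$.
\end{proof}

\subsection{Presentation of $\LG\lmod_{\le r}$}

\begin{thm}\label{main}
The functor $R:\LG\lmod_{\le r}\to\Coef_r$ is a $\V$-linear equivalence, with inverse $L$.
\end{thm}

The proof occupies this subsection. Fix a coefficient system $C$, a cell $\rho_0\in\Sigma$, and a point $x\in\rho_0$. With the notation of Proposition~\ref{collapse}, define diagrams $D_i:\Sigma^{\mathrm{op}}\to\V$ by
\[
D_i(\tau)=[X_{i,\tau}]^{U_x}\otimes_{P_\tau}C_\tau .
\]
Lemmas~\ref{formula} and~\ref{formal}(iii) show that $L(C)^{U_x}\simeq\colim_i\colim D_i$.

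\begin{lem}\label{same}
Suppose that $\bff^x=\bg$, and let $\tau\le\rho$ be the types of $\bff$ and $\bg$. Then the map
\[
[O_\bg]^{U_x}\otimes_{P_\rho}C_\rho\to[O_\bff]^{U_x}\otimes_{P_\tau}C_\tau
\]
is an equivalence.
\end{lem}
\begin{proof}
Choose $m\in\bN\cap\LG^\circ$ with $\bg=m\rho$, so that $\bff=m\tau$. Conjugation by $m$ turns $C_\tau$ into a $P_\bff$-module $M$ with $M=M^{U_\bff}$. Since $C$ is a coefficient system, it turns $C_\rho$ into $M^{U_\bg}$. By Proposition~\ref{collapse}(iv), the groups $I\cap P_\bff$ and $I\cap P_\bg$ coincide; call this group $I'$. By Lemma~\ref{formal}(ii), our map is
\[
[I/U_x]\otimes_{I'}M^{U_\bg}\to[I/U_x]\otimes_{I'}M .
\]
The subgroup $U_x$ is normal in $I$. Hence $V=U_x\cap P_\bg$ is normal in $I'$, and the right action of $I'$ on $I/U_x$ factors through $I'/V$. So the functor $[I/U_x]\otimes_{I'}(-)$ factors through $(-)_V\simeq(-)^V$. Finally, $U_\bg\subset U_\bff V$ implies that $(M^{U_\bg})^V=M^V$.
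\end{proof}

\begin{lem}\label{step}
For $i>0$, the map $\colim D_{i-1}\to\colim D_i$ is an equivalence.
\end{lem}
\begin{proof}
Let $\rho$ be the type of $\bg_i$, and let $\Sigma_\rho\subset\Sigma$ be the set of faces of $\rho$. Let $Q\subset\Sigma_\rho$ be the set of types of cells in $\bar\bg_i\cap Y_{i-1}$. Both subsets are closed under taking faces. Both have contractible nerves, the second by Proposition~\ref{collapse}(ii).

For $M\in\V$ and $S\subset\Sigma$ closed under faces, let $M_S$ be the diagram which is constant with value $M$ on $S$ and zero elsewhere. It is a left Kan extension from $S^{\mathrm{op}}$. So its colimit is $M$ when $S$ is contractible. Put $A=D_{i-1}(\rho)$ and $B=D_i(\rho)$, and consider the square
\[
\begin{tikzcd}
A_{\Sigma_\rho}\sqcup_{A_Q}B_Q\ar[r]\ar[d]&B_{\Sigma_\rho}\ar[d]\\
D_{i-1}\ar[r]&D_i .
\end{tikzcd}
\]
The right map is given by the transition maps of $D_i$. The left map exists because $D_{i-1}\to D_i$ is termwise fully faithful, and is an equivalence on $Q$.

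We claim that this square is a pushout. At a type $\tau\notin\Sigma_\rho\smallsetminus Q$, both horizontal maps are equivalences. At $\tau\in\Sigma_\rho\smallsetminus Q$, let $\bff$ be the face of $\bg_i$ of type $\tau$. Then
\[
X_{i,\tau}=X_{i-1,\tau}\sqcup O_\bff,\qquad X_{i,\rho}=X_{i-1,\rho}\sqcup O_{\bg_i},\qquad O_{\bg_i}\subset O_\bff .
\]
In particular $X_{i-1,\rho}=X_{i-1,\tau}\cap X_{i,\rho}$, so we have the square of~\ref{setup}. It is a pushout by Proposition~\ref{blowup} and Lemma~\ref{same}.

On colimits, the upper map becomes the equivalence $A\sqcup_AB\to B$. Hence the lower map also becomes an equivalence.
\end{proof}

\subsubsection{Proof of Theorem~\ref{main}}
We have $X_{0,\tau}=P_\tau$ if $\tau\le\rho_0$, and $X_{0,\tau}=\emptyset$ otherwise. In the first case $D_0(\tau)=C_\tau^{U_x}\simeq C_{\rho_0}$. Hence $\colim D_0\simeq C_{\rho_0}$. By Lemma~\ref{step}, the unit $C\to RL(C)$ is an equivalence for every coefficient system $C$.

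The functor $L$ lands in $\LG\lmod_{\le r}$, and $R$ lands in $\Coef_r$. By the triangle identity, $R$ sends the counit $LR(C)\to C$ to an equivalence for every $C\in\LG\lmod$. If $C$ has depth $\le r$, conservativity shows that the counit itself is an equivalence. \qed

\subsection{The depth projector}

\begin{prop}\label{projector}
For every $C\in\LG\lmod$, the counit $\epsilon:LR(C)\to C$ has an $\LG$-linear right adjoint $\epsilon^R$, and the unit $\mathrm{id}\to\epsilon^R\epsilon$ is invertible. Thus $LR(C)$ is the full subrepresentation generated by the $C^{U_\tau}$.
\end{prop}
\begin{proof}
Write $LR(C)$ as a colimit using Lemma~\ref{formula}. The transition maps have right adjoints, by the argument for $f_1$ and $f_3$ in Proposition~\ref{blowup}. So do the components
\[
[\LG^\circ]\otimes_{P_\tau}C^{U_\tau}\to[\LG^\circ]\otimes_{P_\tau}C\simeq[\LG^\circ/P_\tau]\otimes C\to C,
\]
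because $\LG^\circ/P_\tau$ is ind-proper. Now (V3) and Lemma~\ref{formal}(i) give $\epsilon^R$. Since $R(\epsilon)$ is an equivalence, the unit $\mathrm{id}\to\epsilon^R\epsilon$ is invertible on each $LR(C)^{U_\tau}$. These generate $LR(C)$ as a representation.
\end{proof}

\subsubsection{The Hecke category}\label{hecke}
Let $\cH_r=\bigoplus_{\tau,\rho}e_\tau[\LG]e_\rho$ be the algebra of $\V$-linear endomorphisms of the functor $C\mapsto\bigoplus_\tau C^{U_\tau}$ on $\LG\lmod_{\le r}$. The value of $e_\tau[\LG]e_\rho$ on a point is $\Shv(U_\tau\backslash\LG/U_\rho)$, and the product is convolution. The functor is conservative, and it commutes with colimits and tensoring. The Barr--Beck theorem therefore identifies $\LG\lmod_{\le r}$ with $\cH_r$-modules. Consequently
\[
LR(C)\simeq\cX\otimes_{\cH_r}\cX^\vee\otimes_{\LG}C,\qquad\text{where }\cX^\vee=\bigoplus_\tau e_\tau[\LG].
\]

\section{Applications}\label{s-app}

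From now on we are in the \'etale setting. We prove the theorems stated in~\ref{intro3} and~\ref{intro4}.

\subsection{Close fields}

Let $K'$ be a second field with residue field $k$. Suppose we are given an isomorphism $\fo/\pi^n\simeq\fo'/\pi'^n$ which is the identity on $k$ and sends $\pi$ to $\pi'$. Objects attached to $K'$ are marked with a prime. The two apartments are identified, and so are the two posets $\Sigma$. We write $e_{y,s}$ for the idempotent attached to $G_{y,s+}$.

By the \emph{arithmetic case} we mean the following. The fields $K,K'$ are the completed maximal unramified extensions of local fields $F,F'$. The isomorphism comes from $\fo_F/\pi^n\simeq\fo_{F'}/\pi'^n$. We are also given a pinned automorphism of $G$ of finite order. It defines unramified groups over $F$ and $F'$, and hence Frobenius automorphisms $\sigma$ of $\LG$ and $\LG'$, which preserve $\cA$ and $\ba$.

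\begin{thm}\label{close}
Let $r<n$. There is a $\V$-linear equivalence
\[
\LG\lmod_{\le r}\simeq\LG'\lmod_{\le r}
\]
which intertwines $U_\tau$-invariants with $U'_\tau$-invariants. It induces an equivalence of algebras $\cH_r\simeq\cH_r'$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item It sends $e_{y,s}\,\delta_m\,e_z$ to $e'_{y,s}\,\delta_m\,e'_z$, for all $y,z\in\bar\ba$, $m\in\bN$ and $0\le s\le r$.
\item In the arithmetic case, it is $\sigma$-equivariant.
\end{enumerate}
\end{thm}

The congruence subgroup in~\eqref{e3} is the case where $y$ is the origin and $r=n-1$.

\begin{lem}\label{trunc}
For $r<n$, there is an isomorphism $\cO_r\simeq\cO'_r$ of categories enriched in schemes. It matches the morphisms given by elements of $\bN$, and the subgroups $G_{y,s+}/U_y$. In the arithmetic case it commutes with $\sigma$.
\end{lem}
\begin{proof}
We use the Bruhat--Tits group schemes over $\BZ[u]$; see~\cite[3.2, 3.9]{BT} and~\cite[\S4]{PZ}. For each $\tau$ there is a smooth group scheme $\mathcal G_\tau$ over $\BZ[u]$ with connected fibers, which is equal to $G$ over $\BZ[u^{\pm1}]$. It has an open big cell, the product of $T$ and the root groups. Here the root group of $\alpha$ is parametrized by $c\mapsto x_\alpha(u^jc)$, where $j$ is the least integer with $\alpha+j\ge0$ on $\tau$. Base change along $u\mapsto\pi$ gives the parahoric group scheme. If $\omega\rho\ge\tau$, then conjugation by $\dot\omega$ is regular on the big cell, so it extends to a homomorphism $\mathcal G_\rho\to\mathcal G_\tau$ \cite[1.2.13]{BT}.

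For any $\BZ[u]$-algebra $A$, we can therefore form a category $\mathcal T(A)$ with set of objects $\Sigma$. A morphism $\rho\to\tau$ is a symbol $p\dot\omega$ with $\omega\rho\ge\tau$ and $p\in\mathcal G_\tau(A)$. Composition is given by
\[
(p_1\dot\omega_1)(p_2\dot\omega_2)=\big(p_1\cdot\operatorname{Ad}_{\dot\omega_1}(p_2)\cdot c\big)\dot\omega_3,
\]
where $\dot\omega_1\dot\omega_2=c\,\dot\omega_3$ with $c\in T(\BZ)$. The category $\cO_r$ is the quotient of $\mathcal T(\fo)$ in which $p$ is taken modulo $U_{\omega\rho}$.

The kernel of $\mathcal G_\tau(\fo)\to\mathcal G_\tau(\fo/\pi^n)$ is $G_{\tau,n}$. Since $r<n$, it is contained in $U_\tau\subset U_{\omega\rho}$. So $\cO_r$ is a quotient of $\mathcal T(\fo/\pi^n)$. By (B1), the images of $U_{\omega\rho}$ and $G_{y,s+}$ in $\mathcal G_\tau(\fo/\pi^n)$ lie in the big cell. They are cut out by congruences modulo powers of $u$, with exponents that do not depend on $K$.

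For points with values in a perfect $k$-algebra $S$, the same description holds with $\fo/\pi^n$ replaced by $W(S)\otimes_{W(k)}\fo/\pi^n$. Thus $\cO_r$ is constructed functorially from the $W(k)[u]$-algebra $\fo/\pi^n$ and the pinned group $G$. This gives the isomorphism and its compatibility with $\sigma$. Finally, an element $m\in\bN$ with $m\rho\ge\tau$ has the form $p\dot\omega$, where $p$ is a product of an element of $T(\BZ)$ and standard lifts of reflections fixing $\tau$. Hence $p\in\mathcal G_\tau(\BZ[u])$, and the morphism $m$ comes from $\mathcal T(\BZ[u])$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{close}}
The group $U_\rho/U_\tau$ is the stabilizer of $1\in\cO_r(\rho,\tau)$. So Lemma~\ref{trunc} gives $\Coef_r\simeq\Coef'_r$, compatibly with the functors $C\mapsto C_\tau$ and with $\sigma$. Theorem~\ref{main} now yields the first equivalence. Passing to endomorphisms of these functors gives an equivalence $\cH_r\simeq\cH'_r$ of algebras under $[\cO_r]\simeq[\cO_r']$, and proves (ii).

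For (i), the object $e_{y,s}$ comes from $[\cO_r]$, so it suffices to treat $e_y\delta_me_z$. List the cells met by the segment from $mz$ to $y$ as $m_0\tau_0,\dots,m_l\tau_l$, with $\tau_j\in\Sigma$ and $m_j\in\bN$. Allowing repetitions, we may take $m_0=m$ and $m_l=1$. By~\eqref{idem}, the object $e_y\delta_me_z$ is the product of the objects
\[
e_{\tau_{j+1}}\,\delta_{h_j}\,e_{\tau_j},\qquad h_j=m_{j+1}^{-1}m_j .
\]
Of two consecutive cells, one is a face of the other. If $h_j\tau_j\ge\tau_{j+1}$, the displayed object is the image of the morphism $h_j$ of $\cO_r$. Otherwise it is the right adjoint of the image of the morphism $h_j^{-1}$. In both cases it is preserved by the equivalence. \qed

\subsection{The local Langlands category as a trace}

In this subsection we consider a single local field $F$ and an unramified group.

\subsubsection{}\label{isoc}
Let $\Isoc=\Isoc_{G,F}$ be the quotient stack of $\LG$ by $\sigma$-conjugation. We recall some facts from~\cite[\S3]{Zhu}. The category $\Shv(\Isoc)$ is defined by means of $!$-pullbacks, and it satisfies \'etale descent. The stack has locally closed strata $i_b$, indexed by $b\in B(G)$. The stratum of $b$ is the classifying stack of the locally profinite group $G_b(F)$, and its category of sheaves is the derived category $\Rep(G_b(F))$ of smooth representations. The functor $i_b^!$ has a fully faithful left adjoint $i_{b!}$.

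Let $\Rep(G_b(F))_{\le r}$ be generated by the compact inductions of the trivial representation from the subgroups $G_b(F)_{\bar y,r+}$, where $\bar y$ runs over the building of $G_b(F)$. Let $\Shv(\Isoc)_{\le r}$ be generated by the images of these categories under the functors $i_{b!}$. Here generation is under colimits and shifts.

For an algebra $A$ in $\V$ with an automorphism $\sigma$, let $\HH(A,\sigma)\in\V$ be the Hochschild homology of the twisted bimodule $A_\sigma$. When $A=[\LG]$, the cyclic bar construction is obtained by applying $[-]$ to the nerve of the $\sigma$-conjugation action. Hence
\[
\Shv(\Isoc)\simeq\Hom_\V(\HH([\LG],\sigma),\one).
\]
We thus regard a sheaf $\cF$ as a functional on $[\LG]$ which satisfies $\cF(ab)\simeq\cF(b\,\sigma(a))$. Concretely, $\cF(e_y\delta_g)$ is $\Hom(\omega,\cF|^!_{U_yg})$, where $\omega$ is the dualizing sheaf of the coset $U_yg$.

\begin{thm}\label{trace}
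Restriction of functionals to $\cH_r$ gives an equivalence
\[
\Shv(\Isoc)_{\le r}\simeq\Hom_\V(\HH(\cH_r,\sigma),\one).
\]
\end{thm}

We first determine when all the complexes $\cF(e_y\delta_g)$ vanish. The theorem will then follow from Proposition~\ref{projector}.

\subsubsection{Straight pairs}\label{straight}
A sheaf on a finite type scheme is zero if, after every algebraically closed extension of $k$, its $!$-stalks at all rational points vanish. This follows by noetherian induction. By a \emph{pair} $(y,g)$ we will therefore mean a point of the building and a rational point of $\LG$, taken after any such extension. Put $\phi=g\sigma$. It acts on the building by an isometry, and on $\LG$ by $h\mapsto g\sigma(h)g^{-1}$. Call the pair \emph{straight} if $y$ is fixed by $\phi$ or lies on an axis of $\phi$.

We recall the description of straight pairs, compare~\cite{CN}. Let $b$ be the class of $g$, and let $M$ be the centralizer of its Newton cocharacter $\nu$. By~\cite{Kot}, $\phi$ is the Frobenius of the $F$-form $G_b$ of $M$. Its fixed points in the reduced building of $M$ form the building of $G_b(F)$. Above each of them, $\phi$ has an axis in the direction of $\nu$, or a fixed point if $\nu$ is central. All axes of $\phi$ are parallel~\cite[II.6.8]{BH}, so all of them lie in the building of $M$. Thus the points $y$ for which $(y,g)$ is straight surject onto the building of $G_b(F)$. If $y\mapsto\bar y$, then unramified descent of the Moy--Prasad filtration gives
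\[
G_b(F)\cap U_y=G_b(F)_{\bar y,r+}.
\]

\begin{lem}\label{lang}
If $(y,g)$ is straight, then $\cF(e_y\delta_g)\simeq(i_b^!\cF)^{G_b(F)_{\bar y,r+}}$, naturally in $\cF$.
\end{lem}
\begin{proof}
We use successive approximation, as in~\cite[\S2]{GHKR}. Put $U^\flat=U_y\cap\phi^{-1}(U_y)$ and $J=G_b(F)_{\bar y,r+}$. We claim that
\[
\lambda:U^\flat\to U_yg,\qquad h\mapsto h^{-1}g\sigma(h)=h^{-1}\phi(h)\,g
\]
is a torsor for the profinite group $J$.

Let $N^\pm$ be the two opposite unipotent radicals defined by $\nu$. Since $\phi$ translates $y$ along $\nu$, we can label them so that $\phi(N^+_{y,s})\subset N^+_{y,s+}$ and $\phi^{-1}(N^-_{y,s})\subset N^-_{y,s+}$ for all $s$. Also $\phi(M_{y,s})=M_{y,s}$. Let $s>r$ and $v\in G_{y,s}$. Take $h=h^+h^0\phi^{-1}(h^-)\in U^\flat$, where $h^\pm\in N^\pm_{y,s}$ and $h^0\in M_{y,s}$. In the abelian group $G_{y,s}/G_{y,s+}$, we have
\[
h^{-1}v\,\phi(h)\equiv v-h^++(\phi(h^0)-h^0)+h^- .
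\]
By Lang's theorem, $h$ can be chosen to make this zero. In families, this is possible after a finite \'etale cover. Iterating over $s$ shows that $\lambda$ has a section over a tower of finite \'etale covers. Two lifts differ by a $\phi$-fixed point of $U^\flat$. The contraction properties force such a point to lie in $M$, hence in $J$. This proves the claim.

It follows that $\cF|^!_{U_yg}$ is the sheaf associated to this torsor and the representation $i_b^!\cF$. Since $U^\flat$ is acyclic and $J$ is a pro-$p$ group, its cohomology is $(i_b^!\cF)^J$.
\end{proof}

The next argument is a metric version of the reduction to straight elements of He and Nie~\cite{HN}.

\begin{lem}\label{reduce}
If $\cF(e_y\delta_g)=0$ for all straight pairs, then $\cF(e_y\delta_g)=0$ for all pairs.
\end{lem}
\begin{proof}
Fix a Euclidean metric on the building which is invariant under $\LG$ and $\sigma$. Let $\mu(y,g)$ be the minimum of $\operatorname{dist}(y_0,\phi y_0)$ as $y_0$ runs over the closed cell of $y$. After conjugation, $y\in\bar\ba$ and $g\in ImI$ for some $m\in\bN$, and then $\mu(y,g)=\mu(y,m)$. So $\mu$ takes finitely many values below any bound, and we can induct on it.

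Let $y_0$ attain the minimum. Since $U_{y_0}\subset U_y$, we have $e_y=e_{y_0}e_y$. Hence $\cF(e_y\delta_g)$ is the cohomology of a sheaf on $U_{y_0}\backslash U_y$ with $!$-stalks $\cF(e_{y_0}\delta_{vg})$, for $v\in U_y$. Each such $v$ fixes $y_0$, so $\operatorname{dist}(y_0,v\phi y_0)=\mu$. It therefore suffices to treat pairs $(y,g)$ with $\operatorname{dist}(y,\phi y)=\mu$. If $\mu=0$, such a pair is straight.

Otherwise, put $z=\phi y$, and let $y'$ be the midpoint of $[y,z]$. We have $\delta_g\,\sigma(e_y)=e_z\delta_g$. The trace property and~\eqref{idem} give
\[
\cF(e_y\delta_g)\simeq\cF(e_ye_z\delta_g)\simeq\cF(e_ye_{y'}e_z\delta_g)\simeq\cF(e_{y'}e_z\delta_g).
\]
As before, the right side vanishes if $\cF(e_{y'}\delta_{vg})=0$ for all $v\in U_z$. Put $\phi'=v\phi$. Since $v$ fixes $z$, we have $\phi'y=z$, and therefore
\[
\operatorname{dist}(y',\phi'y')\le\operatorname{dist}(y',z)+\operatorname{dist}(\phi'y,\phi'y')=\mu .
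\]
If the inequality is strict, the inductive hypothesis applies to $(y',vg)$. If it is an equality, then $z\in[y',\phi'y']$. In that case the translates of $[y,z]$ by the powers of $\phi'$ form a local geodesic. Since the building is CAT(0), this is an axis, so $(y',vg)$ is straight.
\end{proof}

\subsubsection{Proof of Theorem~\ref{trace}}
Apply Proposition~\ref{projector} to $C=[\LG]$. By~\ref{hecke}, we get a map of bimodules
\[
\epsilon:\cX\otimes_{\cH_r}\cX^\vee\to[\LG].
\]
Its right adjoint is a map of bimodules by Lemma~\ref{formal}(i), and $\epsilon^R\epsilon\simeq\mathrm{id}$. Take $\sigma$-twisted Hochschild homology over $[\LG]$. Since $\cX^\vee\otimes_{\LG}\cX\simeq\cH_r$, cyclic invariance identifies the source with $\HH(\cH_r,\sigma)$. Applying $\Hom_\V(-,\one)$, we obtain the restriction functor
\[
\epsilon^*:\Shv(\Isoc)\to\Hom_\V(\HH(\cH_r,\sigma),\one),
\]
together with a fully faithful left adjoint $(\epsilon^R)^*$. So $\epsilon^*$ restricts to an equivalence on the left orthogonal of its kernel.

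A sheaf $\cF$ lies in this kernel if and only if it vanishes on the image of $\cX\otimes\cX^\vee$. By the trace property, this means that it vanishes on each $e_\tau[\LG]$. Passing to $!$-stalks on $U_\tau\backslash\LG$ and conjugating, the condition becomes $\cF(e_y\delta_g)=0$ for all pairs. By Lemmas~\ref{lang} and~\ref{reduce}, this is equivalent to
\[
(i_b^!\cF)^{G_b(F)_{\bar y,r+}}=0\qquad\text{for all $b$ and $\bar y$}.
\]
Thus the kernel is the right orthogonal of $\Shv(\Isoc)_{\le r}$, and its left orthogonal is $\Shv(\Isoc)_{\le r}$. \qed

\subsection{The local Langlands categories of close fields}

We return to the arithmetic case with two fields. Every $\sigma$-conjugacy class meets $\bN$ and is determined by its Newton and Kottwitz invariants~\cite{Kot,GHKR}. For an element of $\bN$, these invariants do not depend on the field. This identifies the two sets $B(G)$.

\begin{thm}\label{llc}
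Let $F$ and $F'$ be $n$-close, and let $r<n$. There is an equivalence
\[
\Phi:\Shv(\Isoc_{G,F})_{\le r}\simeq\Shv(\Isoc_{G,F'})_{\le r}.
\]
For all $b\in B(G)$ and $0\le s\le r$, it restricts along $i_{b!}$ to a $t$-exact equivalence
\[
\Rep(G_b(F))_{\le s}\simeq\Rep(G_b(F'))_{\le s}.
\]
\end{thm}
\begin{proof}
Theorem~\ref{close} gives $\HH(\cH_r,\sigma)\simeq\HH(\cH'_r,\sigma)$. Together with Theorem~\ref{trace}, this defines $\Phi$.

Let $(y,m)$ be a straight pair with $y\in\bar\ba$ and $m\in\bN$. Straightness involves only the action of $m\sigma$ on $\cA$, so it does not depend on the field. By Lemma~\ref{lang}, applied with $s$ in place of $r$, the functor
\[
\cF\mapsto\cF(e_{y,s}\,\delta_m\,e_{\sigma y})\simeq\cF(e_{y,s}\,\delta_m)
\]
is corepresented by
\[
Q_{y,m,s}=i_{b!}\,\operatorname{ind}_{G_b(F)_{\bar y,s+}}^{G_b(F)}\Lambda .
\]
Theorem~\ref{close}(i) therefore gives $\Phi(Q_{y,m,s})\simeq Q'_{y,m,s}$. The inductions which appear here are projective representations. So it remains to show that every $(b,\bar y)$ arises from such a pair, up to conjugation.

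By~\ref{straight}, $(b,\bar y)$ comes from some straight pair $(y,g)$. By~\cite[5.1]{BT}, the group $G_b$ has a maximal $K$-split torus which is defined over $F$ and whose apartment contains $\bar y$. Over $K$, this is a $\phi$-stable split maximal torus of $G$ whose apartment contains $y$. After conjugation, we may assume that it is $T$ and that $y\in\bar\ba$. Then $g\in N(K)=T(\fo)\cdot\bN$. By Lang's theorem, $\sigma$-conjugation by an element of $T(\fo)$ moves $g$ into $\bN$, and it does not move $y$.
\end{proof}

\subsubsection{}
Put $I_n=G_{y,n}$ for a point $y\in\ba$. For $r<n$, this group is contained in every $U_\tau$. It equals $U_y$ when $r$ is close to $n$. So the kernel computed in the proof of Theorem~\ref{trace} is the same for all such $r$, and therefore so is $\Shv(\Isoc)_{\le r}$. We denote this category by $\Shv(\Isoc)_{<n}$.

Let $\operatorname{Loc}^{<n}_{F}$ be the stack of Langlands parameters for $G$ which are trivial on $I_F^n$.

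\begin{cor}\label{transfer}
Let $F$ and $F'$ be $n$-close. Then an equivalence
\[
\Shv(\Isoc_{G,F})_{<n}\simeq\operatorname{IndCoh}_{\mathrm{Nilp}}(\operatorname{Loc}^{<n}_F)
\]
exists if and only if the corresponding equivalence exists for $F'$. In particular, if it exists for all $p$-adic fields, then it exists for all local fields of characteristic $p$.
\end{cor}
\begin{proof}
The left sides agree by Theorem~\ref{llc}, and the right sides agree by~\eqref{e2}. Every local field of characteristic $p$ is $n$-close to a $p$-adic field.
\end{proof}

\end{document}
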